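\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{construction}[equation]{Construction}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\D}{\mathcal D}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\ot}{\otimes}
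\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wW}{\widehat W}
\newcommand{\wT}{\widetilde\Theta}
\newcommand{\claim}[1]{\smallskip\noindent{\bf #1}}
\renewcommand{\theenumi}{\alph{enumi}}

\title{The Inverse System of a Rigid Gorenstein $K$-Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Macaulay's inverse system, Gorenstein $K$-algebras, rigid algebras}
\subjclass[2020]{Primary: 13D10, 13H10; Secondary: 13E10, 14C05}

\begin{document}

\begin{abstract}
Macaulay's inverse system describes a Gorenstein $K$-algebra of positive dimension as a lifting of an Artinian one. It is an old question whether every non-reduced Artinian algebra has a non-trivial deformation. We show that the answer is negative even for Gorenstein algebras: in characteristic zero there are quartic forms whose apolar algebras are rigid. Such an algebra lifts only to power series rings over itself. No smaller socle degree is possible in the standard graded case.
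\end{abstract}

\maketitle

\section{Introduction}

Artinian Gorenstein algebras are the level algebras of type one. By Macaulay's theorem \cite{Mac} each local one is encoded by a single polynomial. Elias and Rossi \cite{ER} extended this correspondence to Gorenstein algebras of positive dimension, and Masuti and Tozzo \cite{MT} extended it to level algebras. In both works the inverse system is built step by step from that of an Artinian reduction $A$, so the algebra constructed is a deformation of $A$. One lifting always exists, namely the cone $A[\![z_1,\ldots,z_d]\!]$, see \cite[Section 5]{MT}. It is natural to ask whether there is always another one.

\vskip 2mm
The algebra $A$ is \emph{rigid} if the module $T^1(A)$ of its first order deformations is zero. Whether a non-reduced Artinian algebra can be rigid is a long-standing problem; see \cite{Gre} and \cite{JelOpen} for surveys of the deformation theory involved. We know of no example in the literature, Gorenstein or not. A non-reduced smoothable algebra is not rigid, and this covers complete intersections and Gorenstein algebras of length at most $13$ \cite{CJN}. The closest results in the other direction concern algebras with small tangent space, introduced by Iarrobino and Emsalem \cite{IE} and studied in \cite{Sha}, \cite{IK}, \cite{Jel} and \cite{Sza}. These have no non-trivial deformations of negative degree, but the known examples still move in families. In this paper we prove the following.

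\begin{theorem*}
Let $K$ be a field of characteristic zero. For infinitely many $n$ there is a quartic form $F$ with rational coefficients such that $A=K[x_1,\ldots,x_n]/\ann(F)$ is a rigid Artinian Gorenstein algebra of embedding dimension $n$.
\end{theorem*}

In Section \ref{S:def} we recall how $T^1(A)$ is read off from the inverse system of $I^2$, where $I=\ann(F)$. Two requirements compete. In degree three the ideal must contain few quadrics, as it does for a general form. In degree four it must contain so many quadrics that $F$ cannot move without losing some of them.

\vskip 2mm
In Section \ref{S:matrices} we meet both requirements on a small scale, with a general space $W$ of matrices of density slightly above $1/3$. The arguments are by specialization, in the spirit of \cite{AOP}. In Section \ref{S:form} we construct $F$ as a sum of twisted traces of products of four large matrices of variables. The summands are indexed by lines in a plane over a finite field. Together they fill out $W$, and wherever lines meet their second derivatives can be made to cancel. These cancellations are what fixes all the parameters.

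\vskip 2mm
In Section \ref{S:square} we compute the inverse system of $I^2$ and prove the theorem (Theorem \ref{thm:main}). To separate the summands of $F$ we use the classical decomposition of mixed tensors by contractions (see \cite{BCH}), together with the near orthogonality of overlapping contractions, known in quantum information as monogamy of entanglement. In Section \ref{S:cons} we give some consequences. The proof uses no computer calculation. The examples are very large, and we do not try to optimize their size.

\section{Inverse Systems and Deformations}\label{S:def}

Since $T^1$ commutes with field extensions, we work over $\C$ and make sure that $F$ is defined over $\Q$. Let $V$ be a vector space of dimension $n$, with basis $X_1,\ldots,X_n$. The ring $R=\Sym V^*=\C[x_1,\ldots,x_n]$ acts on $\D=\Sym V$ by differentiation, denoted by $\circ$. For an ideal $J$ we write $J^\perp=\{G\in\D: J\circ G=0\}$. Let $F\in\D_s$ be non-zero, $I=\ann_R(F)$ and $A=R/I$. Recall that $T^1(A)$ is the cokernel of $\Der(R,A)\to\Hom_R(I,A)$, see \cite{Har}. The following description is well known (compare \cite{IK}, \cite{Sza}).

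\begin{proposition}\label{prop:T1}
$T^1(A)\cong (I^2)^\perp/(I^\perp+V\cdot I^\perp)$.
\end{proposition}
\begin{proof}
We have $A\cong I^\perp$. By Matlis duality, sending $G$ to the map $f\mapsto f\circ G$ identifies $(I^2)^\perp/I^\perp$ with $\Hom_R(I,I^\perp)$. For $f\in I$ and $g\in I^\perp$ we have $f\circ(X_ig)=(\partial f/\partial x_i)\circ g$. Hence the derivations correspond to $V\cdot I^\perp$.
\end{proof}

Suppose that $s=4$ and $I_1=0$, and put $\gl\cdot F=V\cdot (R_1\circ F)$. Then $A$ is rigid if and only if
\begin{equation}\label{eq:goal}
V\cdot I^\perp_2=\D_3,\qquad (I^2)^\perp_4=\gl\cdot F,\qquad (I^2)^\perp_5=V\cdot F,\qquad (I^2)^\perp_6=0.
\end{equation}
In the last three equalities the inclusion $\supseteq$ always holds.

\begin{remark}\label{rem:small}
If $I_1=0$ and $A$ is rigid, then $V\cdot I_2^\perp=\D_3$ for any $s\geq1$, so $\dim A_2\geq (n+1)(n+2)/6$. If $s\leq 3$, then $\dim A_2\leq n$, and hence $n\leq 2$. But then $A$ is a complete intersection, which is not rigid. So the socle degree is at least four.
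\end{remark}

\section{Spaces of Matrices}\label{S:matrices}

Let $E=\C^b$, where $b$ is a large multiple of $24$. The factors of $E^{\ot r}$ are called \emph{slots}. For a subspace $U\subseteq E\ot E$, we let $U_{ij}\subseteq E^{\ot r}$ be the tensor product of $U$, placed in slots $i,j$, with $E$ in the other slots. For $a\in\End(E)$, we let $a^{(i)}$ be its action in slot $i$. For $w\in E\ot E$ and $x\in E^*$, the contractions in the first and second slot are $xw$ and $wx$, the transpose is $w^T$, and $\im w=wE^*$. The three partitions $p=(ij|kl)$ of $\{1,2,3,4\}$ are called \emph{pairings}, and $U_p=U_{ij}+U_{kl}$.

\begin{lemma}\label{lem:blocks}
Let $E'=\bigoplus E_i$ with $\dim E_i=8$. For $i<j$ let $W^{ij}\subseteq E_i\ot E_j$ be general of dimension $24$. Let $W'$ be the sum of these spaces and their transposes. Then $W'_{12}\cap W'_{13}=0$ in $E'^{\ot3}$, and $\bigcap_pW'_p=0$ in $E'^{\ot4}$.
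\end{lemma}
\begin{proof}
We may treat each multidegree separately. Each assertion is open, so one special example suffices.

For the first assertion the cases to consider are $E_i\ot E_j\ot E_k$ and $E_i\ot E_j\ot E_j$, with $i,j,k$ distinct. In the former take $W^{ij}\subseteq U\ot E_j$ and $W^{ik}\subseteq U'\ot E_k$, where $U,U'$ are complementary halves of $E_i$. In the latter, treat separately the tensors symmetric and skew in the slots $2,3$. Identify $E_i$ with $E_j$, and take $W^{ij}$ inside the skew matrices for the symmetric tensors and inside the symmetric matrices for the skew ones.

For the second assertion, multidegrees $(i,i,j,j)$ are trivial, and $(i,i,i,j)$ follows from the first assertion. For $(i,i,j,k)$, split $E_j=U_j\oplus U'_j$ and $E_k=U_k\oplus U'_k$ into spaces of dimensions $5$ and $3$. Take $W^{jk}\subseteq U_j\ot U_k$, $W^{ij}=E_i\ot U_j'$ and $W^{ik}=E_i\ot U_k'$. Then $W'_{(12|34)}\cap W'_{(13|24)}=0$ in this multidegree.

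There remains the multidegree $(1,2,3,4)$. Split $E_3=E_3^+\oplus E_3^-$ and $E_4=E_4^+\oplus E_4^-$ into halves. With general six-dimensional subspaces $U_i,U_i'\subseteq E_i$ take
\[
W^{13}=U_1\ot E_3^-,\quad W^{23}=U_2\ot E_3^+,\quad W^{14}=U_1'\ot E_4^-,\quad W^{24}=U_2'\ot E_4^+,
\]
and enlarge $W^{34}$ to $E_3^+\ot E_4^-+E_3^-\ot E_4^+$. The components $(+,-)$ and $(-,+)$ of the intersection vanish, by the pairings $(13|24)$ and $(14|23)$ respectively. In the component $(+,+)$ the slots $1,2$ lie in $W^{12}\cap(E_1\ot(U_2\cap U_2'))$. This is zero for general $W^{12}$, since $24+32\leq64$. The component $(-,-)$ is similar.
\end{proof}

\begin{notation}
Let $\kappa=b^2/6+3b$, an even number. For $1\le i\le\kappa$ choose $16$-dimensional subspaces $A_i,A'_i\subseteq E$ and $w_i\in A_i\ot A_i'$. These choices form an irreducible rational variety. The elements of $\Omega=\{w_i,w_i^T\}$ are called \emph{letters}, and $W$ is their span. We put $A_{w_i}=A_i$ and $A_{w_i^T}=A_i'$, and for a letter $\alpha$ and a subspace $B\subseteq E$ we set
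\[
\Omega_\alpha=\Omega\setminus\{\alpha,\alpha^T\},\quad B_\alpha=A_\alpha+A_{\alpha^T},\quad N_\alpha=A_\alpha\ot E+E\ot A_{\alpha^T},\quad M(B)=B\ot E+E\ot B.
\]
For $U,U'\subseteq E\ot E$, we write $U\boxtimes U'\subseteq E^{\ot4}$ for the product with $U$ in slots $1,3$ and $U'$ in slots $2,4$, and similarly for elements. For $\beta\in\Omega_\alpha$ put
\begin{align*}
T_{\alpha\beta}&=\alpha\boxtimes\beta,\qquad L_{\alpha\beta}=\alpha\boxtimes(A_\beta\ot E)+(A_\alpha\ot A_{\alpha^T})\boxtimes\beta,\\
D_{\alpha\beta}&=A_\alpha\ot A_\beta+A_\beta\ot A_{\alpha^T}+A_{\alpha^T}\ot A_{\beta^T}+A_{\beta^T}\ot A_\alpha.
\end{align*}
Reading $T_{\alpha\beta}$ cyclically from slot $2$ gives $T_{\beta\alpha^T}$. We call $(\alpha,\beta)\mapsto(\beta,\alpha^T)$ \emph{rotation}, and its orbits \emph{types}.

An \emph{edge} $i\to j$ is an ordered pair of distinct slots. A \emph{diagram} $\Gamma$ is a set of edges on four slots, no two with the same source or the same target. It is \emph{mixed} if it has edges in two different pairings. Given $\Gamma$ and a type, enlarge $W_{ij}$ by $(D_{\alpha\beta})_{ij}$ for each edge $i\to j$ of $\Gamma$. Let $K(\Gamma)$ be the intersection of the three resulting enlargements of the spaces $W_p$.
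\end{notation}

\begin{proposition}\label{prop:general}
For $b\gg0$ and a general choice, the letters are linearly independent and the following hold.
\begin{enumerate}
\item\label{g:cubic} $W_{12}+W_{13}+W_{23}=E^{\ot3}$ and $W_{12}\cap W_{13}=0$.
\item\label{g:quartic} Take at most eight pairs $\{\alpha,\alpha^T\}$, and let $B$ be the sum of their spaces $A_\alpha,A_{\alpha^T}$. Then the sum is direct, these letters have rank $16$ and span $W\cap M(B)$, and
\[
(W+M(B))_{(12|34)}\cap W_{(13|24)}\cap W_{(14|23)}=0.
\]
\item\label{g:paths} $K(\Gamma)$ is the sum of the spaces $L_{\alpha\beta}$, placed in slots $(i,j,k,l)$, where $(\alpha,\beta)$ runs over the type and $i\to j\to k$ over the paths of $\Gamma$ with $i\neq k$.
\item\label{g:rank} No non-zero element of $E^*\ot E^*$ of rank at most $14$ vanishes on $\Omega_\beta$.
\item\label{g:scalar} Let $B$ be a sum of at most two spaces $B_\beta$, and let $a\in\End(E)$. If $aA_\alpha\subseteq B_\alpha+B$ for all $\alpha$, then $a$ is a scalar modulo $B$.
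\item\label{g:const} Let $\phi:E\to (E\ot E)/(W+M(B_\beta))$ be linear. Suppose that for each $\alpha\in\Omega_\beta$ there is $v_\alpha\in E/B_\beta$ with $\phi(e)=e\ot v_\alpha$ for all $e\in A_\alpha$. Then all $v_\alpha$ are equal.
\end{enumerate}
\end{proposition}
\begin{proof}
We give a special choice for each statement and use semicontinuity.

For the first part of (\ref{g:cubic}), split $E$ into spaces $E_i$ of dimension $6$. Let $W$ contain every $E_i\ot E_i$, and a general $12$-dimensional $W^{ij}\subseteq E_i\ot E_j$ for $i<j$. This needs at most $\kappa$ matrices $w_i$. Only the multidegree $(1,2,3)$ has to be checked. Specialize to $W^{13}=U_1\ot E_3^+$ and $W^{23}=U_2\ot E_3^-$, where $\dim U_i=4$ and $E_3^\pm$ are complementary halves. A general $W^{12}$ is a complement of both $U_1\ot E_2$ and $E_1\ot U_2$, which gives the result.

For (\ref{g:quartic}), let $E=B\oplus E'$, with the chosen letters non-degenerate on independent spaces. Take the other $w_i$ to be independent elements of the spaces $W^{ij}$ of Lemma \ref{lem:blocks}. There is room for them because $3/16>1/6$. This choice also gives the independence of the letters and the second part of (\ref{g:cubic}). Here $W\cap M(B)$ is as small as possible, so all sums in (\ref{g:quartic}) and (\ref{g:paths}) involving $W$ have their general dimension.

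Grade $E$ by $E'$ and the chosen $A_\alpha$. We claim that \emph{a homogeneous tensor in $W_{(13|24)}\cap W_{(14|23)}$ with some slot in $B$ is zero}. In suitable bases the chosen letters are identity matrices. The orthogonal projections onto two identity matrices sharing one slot have a product of norm $1/16$. Note also that $W$ has no component in $B\ot E'$.
\begin{itemize}
\item If one slot lies in $B$, the claim follows from $W'_{12}\cap W'_{13}=0$.
\item If two slots do, one of the two spaces $W_p$ is zero in this degree.
\item If three slots do, the tensor is fixed by two projections whose product has norm $1/16$.
\item If all four do, the projections onto the two spaces $W_p$ have a product of norm at most $4/16$.
\end{itemize}
The claim and Lemma \ref{lem:blocks} give (\ref{g:quartic}).

For (\ref{g:paths}), the stated sum always lies in $K(\Gamma)$. Use the same choice with $B=B_\alpha+B_\beta$, and take a non-zero homogeneous element of $K(\Gamma)$. Call an edge of $\Gamma$ active if its two slots lie in one of the four summands of $D_{\alpha\beta}$. By the claim and Lemma \ref{lem:blocks}, there are active edges in two pairings. They form a path $i\to j\to k$, and after a rotation these slots lie in $A_\alpha,A_\beta,A_{\alpha^T}$. The pair $\{i,k\}$ carries no active edge, and $\{j,l\}$ carries no edge. So the tensor lies in $W_{ik}+W_{jl}$, and hence in $L_{\alpha\beta}$.

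For (\ref{g:rank}), take general $w_i$ of rank one. The matrices of rank at most $14$ form a cone of dimension less than $28b$, and each $w_i$ lowers its dimension until only the origin is left.

For (\ref{g:scalar}), let $e_1,\ldots,e_b$ be a general basis. For each $e$ among the $e_i$ and the $e_1+e_i$, take two letters with $e\in A_\alpha\cap A_{\alpha'}$ and otherwise general. Then $ae\in\C e+B$ for all these $e$, so $a$ is a scalar modulo $B$.

For (\ref{g:const}), use the choice made for (\ref{g:quartic}) with $B=B_\beta$. The letters of $\Omega_\beta$ have rank at most $8$. So we can choose the spaces $A_\alpha$ to span $E$ and to contain a common non-zero vector $e\in E'$. Then the $v_\alpha$ determine $\phi$, and $e\ot(v_\alpha-v_{\alpha'})\in W'$. But $W'$ contains no matrix of rank one, since $W'_{12}\cap W'_{13}=0$.
\end{proof}

From now on we fix such a choice, defined over $\Q$. We record a consequence of (\ref{g:quartic}) and (\ref{g:scalar}):
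\begin{equation}\label{eq:stab}
\text{if }a^{(1)}+a'^{(2)}\text{ preserves }W,\text{ then }a\text{ and }a'\text{ are scalars.}
\end{equation}
Indeed, the image of $\alpha$ lies in $W\cap N_\alpha=\C\alpha$, so $a$ and $a'$ preserve every $A_\alpha$.

\begin{definition}
Let $\beta\in\Omega$ and $w=\sum_{\alpha\in\Omega_\beta}\omega_\alpha\alpha$, and put $C=\im w+\im w^T$. The pair $(w,\beta)$ is \emph{admissible} if $W\cap(C\ot B_\beta+B_\beta\ot C)=0$. A \emph{test} for $(w,\beta)$ is a pair of functionals $\xi,\xi'\in W^\perp$ whose restrictions to $M(B_\beta)$ are $x\ot\eta$ and $x'\ot\eta'$, where
\[
x,x'\in B_\beta^\perp,\qquad xw=0=wx',\qquad \eta\in A_{\beta^T}^\perp,\qquad\eta'\in A_\beta^\perp.
\]
\end{definition}

By Proposition \ref{prop:general}(\ref{g:quartic}), all such $x,x',\eta,\eta'$ come from a test. We write $\xi_{12}$ for contraction with $\xi$ in the slots $1,2$.

\begin{proposition}\label{prop:tests}
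There is a finite set $\mathcal L$ of admissible pairs with integer coefficients $\omega_\alpha$, closed under $\beta\mapsto\beta^T$, with the following property. Let $Z_{\alpha\beta}\in N_\alpha\boxtimes\beta+\alpha\boxtimes N_\beta$ be given for all $\beta\in\Omega_\alpha$. Suppose that for all tests of all $(w,\beta)\in\mathcal L$,
\begin{equation}\label{eq:tests}
\xi_{12}\xi'_{34}\sum_\alpha\omega_\alpha Z_{\alpha\beta}=0\qquad\text{and}\qquad \xi^T_{12}\xi'^T_{34}\sum_\alpha\omega_\alpha Z_{\beta\alpha}=0.
\end{equation}
Then there are $a_1,\ldots,a_4\in\End(E)$ with $Z_{\alpha\beta}=\sum_i a_i^{(i)}T_{\alpha\beta}$ for all $\alpha,\beta$.
\end{proposition}
\begin{proof}
First assume \eqref{eq:tests} for all complex pairs $(w,\beta)$. The two conditions are exchanged by the permutation $(12)(34)$ of the slots. The families $a^{(i)}T_{\alpha\beta}$ satisfy them, so we may subtract these. Write $Z_{\alpha\beta}=\delta_{\alpha\beta}\boxtimes\beta+\alpha\boxtimes\delta'_{\alpha\beta}$.

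\claim{Claim 1:} Modulo $B_\beta\ot B_\beta$, the matrix $\delta'_{\alpha\beta}$ does not depend on $\alpha$. Modulo $B_\alpha\ot B_\alpha$, the matrix $\delta_{\alpha\beta}$ does not depend on $\beta$.

\claim{Proof of Claim 1:} Fix $\beta$ and $\eta$, and let $v_\alpha\in E/B_\beta$ be the class of $\eta\delta'_{\alpha\beta}$. Take $x'=0$, so that $\xi'$ is any functional vanishing on $W+M(B_\beta)$. Then \eqref{eq:tests} says that
\[
xw=0\quad\Longrightarrow\quad\sum\omega_\alpha\, x\alpha\ot v_\alpha\in W+M(B_\beta).
\]
By Proposition \ref{prop:general}(\ref{g:rank}), the map $\omega\mapsto xw$ is onto $E$ for $x\neq0$. So there is a unique linear map $\phi_x$ with $\phi_x(x\alpha)=x\alpha\ot v_\alpha$ modulo $W+M(B_\beta)$ for all $\alpha$. It is a regular function of $x\in\mathbb P(B_\beta^\perp)$, hence constant. As $x\alpha$ runs over $A_{\alpha^T}$, Proposition \ref{prop:general}(\ref{g:const}) shows that the $v_\alpha$ are equal. The same argument with $x=0$ treats $\delta'_{\alpha\beta}\eta'$. The second statement follows by symmetry.

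\claim{Claim 2:} Given $\beta,\eta,\eta'$, there are $a,a'\in\End(E)$ such that for all $\alpha\in\Omega_\beta$
\[
\beta(\eta,\eta')\,\delta_{\alpha\beta}+\delta'_{\alpha\beta}(\eta,\eta')\,\alpha\equiv(a^{(1)}+a'^{(2)})\alpha \pmod{M(B_\beta)}.
\]

\claim{Proof of Claim 2:} By Claim 1, $\sum\omega_\alpha Z_{\alpha\beta}$ is the sum of a tensor $w\boxtimes\delta'$ with $\delta'\in N_\beta$ and a tensor whose slots $2,4$ lie in $B_\beta$. The first is killed both by $\xi_{12}\xi'_{34}$ and by $x\ot\eta\ot x'\ot\eta'$. On the second these two functionals agree. Hence, if $\Delta_\alpha$ is the left side in the claim, then $\sum\omega_\alpha\Delta_\alpha(x,x')=0$ whenever $xw=0=wx'$.

So for $x,x'\ne0$ there is $\Lambda(x,x')\in x\ot E^*+E^*\ot x'$ which takes the value $\Delta_\alpha(x,x')$ on each $\alpha\in\Omega_\beta$. It is unique by Proposition \ref{prop:general}(\ref{g:rank}). It is therefore regular and of bidegree $(1,1)$, that is, bilinear. Modulo $E^*\ot x'$ it equals $x\ot g(x')$, with $g(x')\in E^*/\C x'$ independent of $x$. Since $H^1(\mathcal O)=0$ on $\mathbb P(B_\beta^\perp)$, the function $g$ lifts to a linear map. Subtracting $x\ot g(x')$ leaves $g'(x)\ot x'$ with $g'$ linear. Take $a,a'$ adjoint to extensions of $g',g$. This proves the claim.

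\smallskip
Apply Claim 2 with $\beta(\eta,\eta')=1$. We get $a_\beta,a_\beta'$ with $\delta_{\alpha\beta}\equiv(a_\beta^{(1)}+a_\beta'^{(2)})\alpha$ modulo $\C\alpha+M(B_\beta)$. By Claim 1, $a_\beta-a_\gamma$ maps each $A_\alpha$ into $B_\alpha+B_\beta+B_\gamma$. So it is a scalar modulo $B_\beta+B_\gamma$.

Fix $\beta_1$ and $\beta_2\in\Omega_{\beta_1}$. After changing $a_{\beta_2}$ by a scalar, there is $a$ with $a\equiv a_{\beta_i}$ modulo $B_{\beta_i}$ for $i=1,2$. For any $\beta$, the map $a_\beta-a$ is a scalar modulo $B_\beta+B_{\beta_1}$ and modulo $B_\beta+B_{\beta_2}$, hence modulo $B_\beta$. Construct $a'$ in the same way, and subtract $(a^{(1)}+a'^{(3)})T_{\alpha\beta}$ from $Z_{\alpha\beta}$. Now
\[
\delta_{\alpha\beta}\in\C\alpha+A_\alpha\ot B_\beta+B_\beta\ot A_{\alpha^T},
\]
and Claim 1 forces $\delta_{\alpha\beta}\in\C\alpha$. Doing the same in the slots $2,4$, we reach $Z_{\alpha\beta}=c_{\alpha\beta}T_{\alpha\beta}$ with scalars $c_{\alpha\beta}$. By Claim 2 and Proposition \ref{prop:general}(\ref{g:scalar}), $c_{\alpha\beta}$ does not depend on $\alpha$. By symmetry it does not depend on $\beta$ either. This is the desired conclusion.

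It remains to find $\mathcal L$. By density, rational $x,x'$ suffice in \eqref{eq:tests}. Fix these, together with $\beta$. The conditions are linear in $w$, which runs over $S=\{w: xw=0=wx'\}$. Choose general rational covectors $z_1,\ldots,z_6$, and let $S_i\subseteq S$, for $i=1,2,3$, be defined by $zw=0=wz$ for $z\in\{z_{2i-1},z_{2i}\}$. The four products of these two covectors kill $C\ot B_\beta+B_\beta\ot C$, but no non-zero combination of $\beta$ and $\beta^T$. So every $w\in S_i$ is admissible.

The annihilators of the $S_i$ come from three spaces of matrices whose sum consists of matrices of rank at most $14$, and whose intersection is $x\ot E^*+E^*\ot x'$. By Proposition \ref{prop:general}(\ref{g:rank}), $S=S_1+S_2+S_3$. Thus admissible integral pairs suffice. Finitely many of them suffice, because \eqref{eq:tests} is a linear system in finitely many unknowns.
\end{proof}

\section{Construction of the Dual Generator}\label{S:form}

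Let $\F$ be the field with $q=2^m$ elements, where $m\gg0$, and let $\psi(s)=(-1)^{\Tr s}$. All constants below depend only on the data of Section \ref{S:matrices}. A \emph{line} $c\subseteq\F^2$ is the graph of a function $\ell_c(d)=\lambda_cd+\mu_c$. Its \emph{sign} at a point $(d,h)\in c$ is $\eps_c=\psi(\mu_cd)$.

\begin{construction}\label{con:lines}
We choose lines at random, and give each of them a type. For each $(w,\beta)\in\mathcal L$ repeat the following $m^2$ times. Choose $d\neq0$ and $h,h'$ with $\psi(hd)=1$ and $\psi(h'd)=-1$. The points $(d,h)$ and $(d,h')$ are called twin \emph{centres} for $(w,\beta)$. Through each of them, and for each $\alpha\in\Omega_\beta$, choose $|\omega_\alpha|$ lines of the type of $(\alpha,\beta)$ whose sign at this point is the sign of $\omega_\alpha$.

Then add $m^2$ or $m^2+1$ unconstrained lines of each type, called \emph{free}. We do this so that the total number of lines of a type is odd exactly for the types of the pairs $(w_{2i-1},w_{2i})$. All choices are uniform and independent, subject to the stated conditions. The number of lines is $\nu=O(m^2)$.
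\end{construction}

A \emph{crossing} is a point with $d\neq0$ that lies on exactly two lines, of the same type and with opposite signs there. A \emph{node} is a centre or a crossing. Suppose we are given a non-zero vector $\tau\in\F^2$, elements $k,d_1,d_2\in\F$ and a sign $\epsilon$. We call a node $P=(d,h)$ \emph{good} for these data if $P+\tau$ lies on none of the lines, $d\notin\{d_1,d_2\}$, and $\psi(kd)=\epsilon$ in case $k\neq0$.

\begin{lemma}\label{lem:lines}
For $m\gg0$ the lines can be chosen so that the following hold.
\begin{enumerate}
\item The slopes are distinct. A centre lies only on its own lines, and any other point lies on at most two lines.
\item For all data, and any two lines of the same type not parallel to $\tau$, some third line meets each of them in a good crossing.
\item For all data and all $(w,\beta)\in\mathcal L$, there are twin centres for $(w,\beta)$ which are both good.
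\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) fails with probability $O(\nu^3/q)$. Fix the data, and either two lines $c_1,c_2$ with distinct slopes as in (b), or a pair $(w,\beta)$. The \emph{candidates} are the other free lines of the given type in case (b), and the twin centres with their lines in case (c). They are independent. Call a candidate \emph{suitable} if its two points $P$ have all the required properties, except that $P+\tau$ may lie on a line not belonging to the candidate.

Each candidate is suitable with probability at least $1/20$. In case (c) this is clear. In case (b), a line $\lambda d+\mu$ meets $c_i$ at $d=(\mu+\mu_i)/(\lambda+\lambda_i)$. The sign conditions prescribe
\[
\Tr\frac{(\mu+\mu_i)^2}{\lambda+\lambda_i}\qquad\text{and, if }k\neq0,\qquad\Tr\frac{k^2(\mu+\mu_i)^2}{(\lambda+\lambda_i)^2},\qquad i=1,2.
\]
These are affine functions of $\mu^2$ over $\F_2$. They are independent for all but $O(1)$ values of $\lambda$. The remaining requirements fail with probability $O(1/q)$. Hence there are $30$ suitable candidates, except with probability $e^{-cm^2}$ for a constant $c>0$.

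Call a candidate \emph{spoiled} if some $P+\tau$ lies on a line not belonging to it. In case (b), where $P\in c_i$, we may assume by (a) that this line is not parallel to $c_i$. If $30$ candidates are spoiled, choose a spoiling line for each. A directed graph with out-degrees at most one is $3$-colourable. So we can select $10$ of the candidates, each spoiled by a line belonging to none of the $10$. Conditionally on all the other lines, these are independent events of probability $O(\nu/q)$. So $30$ candidates are spoiled with probability $O(\nu^{20}q^{-10})$. A union bound over the $O(\nu^2q^5)$ cases completes the proof.
\end{proof}

Let $Y$ be the vector space whose basis consists of the \emph{arrows} $st$, with \emph{vertices} $s,t\in\F$. Put $V=E\ot Y$, so that $n=bq^2$. For $Z\in E^{\ot r}$ and arrows $y_1,\ldots,y_r$, let $Z[y_1,\ldots,y_r]\in\D_r$ be the image of $Z\ot y_1\ot\cdots\ot y_r$. We use the same notation in $R$. We also regard forms as symmetric tensors, so they have a \emph{component} at each tuple of arrows.

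A \emph{marked line} $c$ is a line together with one of the four pairs $(\alpha,\beta)$ of its type. We write $T_c$, $L_c$, $D_c$ for the corresponding objects. From now on sums over $c$ run over marked lines. With $d=s+u$ put
\[
\chi_c(s,t,u,v)=\psi\big(\lambda_c(st+tu+uv+vs)+\mu_c(s+t+u+v)\big)=\psi(\mu_cd)\,\psi\big(\ell_c(d)(t+v)\big),
\]
where the products are taken in $\F$. This function is invariant under cyclic permutations. We define
\begin{equation}\label{eq:F}
F=\sum_{s,t,u,v}T^{stuv}[st,tu,uv,vs],\qquad T^{stuv}=\sum_c\chi_c(s,t,u,v)\,T_c .
\end{equation}
Then $T^{stuv}=\sum m_{\alpha\beta}T_{\alpha\beta}$ for an integer matrix $(m_{\alpha\beta})$. By Construction \ref{con:lines} it is a permutation matrix modulo $2$. In particular \emph{it is invertible for all $s,t,u,v$}.

For a point $P$, let $U_P\subseteq E\ot E$ be the smallest subspace with $\sum_{c\ni P}\eps_cT_c\in(U_P)_{12}$. It is zero at a crossing. At a centre for $(w,\beta)$ it lies in
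\[
\im w\ot A_\beta+A_\beta\ot\im w^T+\im w^T\ot A_{\beta^T}+A_{\beta^T}\ot\im w,
\]
so it is killed by every test. Let $\wW\subseteq\D_2$ be spanned by the elements $\zeta[y,y']$ with $\zeta\in W$, and the elements $\sum_t\psi(\ell_c(s+u)t)\,\zeta[st,tu]$ with $\zeta\in D_c$. Two arrows are \emph{distant} if they have no common vertex.

\begin{lemma}\label{lem:quadrics}
Let $I=\ann_R(F)$.
\begin{enumerate}
\item $I_2^\perp\subseteq\wW$, and every component of every $f\in I_2$ lies in $W^\perp$.
\item If $\xi\in W^\perp$ and $y,y'$ are distant, then $\xi[y,y']\in I$.
\item Let $P=(d,h)$ with $d\ne0$, let $s+u=d$, and let $\xi\in(W+U_P)^\perp$. Then $\sum_t\psi(ht)\,\xi[st,tu]\in I$.
\item $I_1=0$ and $V\cdot I_2^\perp=\D_3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f\in R_2$ have components $f_{y,y'}$. It acts either on opposite or on adjacent slots of \eqref{eq:F}. So $f\circ F$ is a combination, with fixed positive coefficients, of
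\[
\Phi=\sum (f_{st,uv})_{13}T^{stuv}\,[tu,vs]\qquad\text{and}\qquad\Psi=\sum(f_{st,tu})_{12}T^{stuv}\,[uv,vs].
\]
The components of $\Phi$ lie in $W$. The form $\Psi$ is a sum of terms $\sum_v\psi(hv)\zeta[uv,vs]$ with $\zeta\in U_{(s+u,h)}$. This gives the first part of (a), and also (b) and (c).

Suppose that $f\circ F=0$. Then all components of $\Psi$ lie in $W$. Take Fourier coefficients in $v$ if $s\neq u$, and in both vertices on the pairs $(sv,vs)$. These coefficients lie in $W\cap U_P$, or in $W\cap(U_P+U_{P'}^T)$ with $P,P'$ of abscissa zero. For a centre the intersection is zero by admissibility. Otherwise at most four lines are involved, and it is zero by Proposition \ref{prop:general}(\ref{g:quartic}). So $\Psi=0$ and $\Phi=0$. Since $(m_{\alpha\beta})$ is invertible, every $f_{st,uv}$ vanishes on $W$.

By Proposition \ref{prop:general}(\ref{g:rank}), $I_2$ contains no non-zero product of linear forms, so $I_1=0$. Finally, a cubic in $R$ orthogonal to $V\cdot I_2^\perp$ has all its partial derivatives in $I_2$. So its components vanish on $W_{12}+W_{13}+W_{23}=E^{\ot3}$.
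\end{proof}

\section{The Inverse System of $I^2$}\label{S:square}

We give $E$ and $Y$ Hermitian products, with the arrows orthonormal. For a line $c$ and an edge $e=(i\to j)$, let $P^c_e$ be the orthogonal projection of $Y^{\ot r}$ onto the tensors whose slots $i,j$ lie in the span of the vectors $\sum_t\psi(\ell_c(s+u)t)\,st\ot tu$. Here $r$ is $4$ or $5$. We call these projections \emph{elementary}. A quantity is \emph{negligible} if it is at most $C\nu^Cq^{-1/2}$ for a constant $C$.

\begin{lemma}\label{lem:angles}
The projections $P_e^c$ and $P^{c'}_{e'}$ commute if $e,e'$ are disjoint, or join the same two slots, or form a path and $c=c'$. In all other cases $\|P_e^cP_{e'}^{c'}\|\leq q^{-1/2}$.
\end{lemma}
\begin{proof}
Write $Y=\C^q\ot\C^q$, and conjugate every slot by the map $st\mapsto\psi(\lambda_cst+\mu_ct)\,st$. Then $P^c_e$ becomes the projection onto $\sum_t t\ot t$ in the second factor of slot $i$ and the first factor of slot $j$. This settles disjoint edges, and paths with $c=c'$. Projections on the same two slots are diagonal in the Fourier bases used in Lemma \ref{lem:quadrics}.

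If $e,e'$ share only their source or only their target, the Cauchy--Schwarz inequality gives the bound $1/q$. Let $e=(1\to2)$, $e'=(2\to3)$ and $c\neq c'$. Fix all vertices except those of the arrow $tu$ in slot $2$. Up to signs of rows and columns, the matrix of inner products between the orthonormal bases of the two images is $q^{-1}\psi((\lambda_c+\lambda_{c'})tu)$. It has norm $q^{-1/2}$.
\end{proof}

Consequently, \emph{a product of elementary projections has norm at most $q^{-1/2}$ unless every two factors are in one of the commuting cases}. To see this, take two factors in the remaining case at minimal distance, and move them together.

The elementary projections belonging to one pair of slots, or to one pairing $p$, commute. Their joint eigenspaces are labelled by the set $\Lambda$ of projections acting as the identity, and we write $\Pi_\Lambda$ for the corresponding projection. The lines occurring in $\Lambda$ with a given edge pass through a common point. So $\Lambda$ has bounded size, and each $\Pi_\Lambda$ is a signed sum of $\nu^{O(1)}$ products of elementary projections.

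\begin{proposition}\label{prop:separate}
For $m\gg0$, every $G\in(I^2)^\perp_4$ can be written as
\begin{equation}\label{eq:G}
G=\sum_c\sum_{s,t,u,v,y}\chi_c(s,t,u,v)\,\Theta^c(vs,y)[st,tu,uv,y],\qquad\Theta^c(vs,y)\in L_c .
\end{equation}
\end{proposition}
\begin{proof}
For a pairing $p$ and a label $\Lambda$, let $W_p(\Lambda)$ be $W_p$ enlarged by $(D_c)_{ij}$ for each $P^c_{i\to j}\in\Lambda$. Let $\mathcal K\subseteq E^{\ot4}\ot Y^{\ot4}$ consist of the tensors $G$ with $\Pi_\Lambda G\in W_p(\Lambda)\ot Y^{\ot4}$ for all $p$ and $\Lambda$. A quartic killed by $I_2^2$ lies in $I_2^\perp\ot\D_2+\D_2\ot I_2^\perp$. So it lies in $\mathcal K$, by Lemma \ref{lem:quadrics}(a).

For a line $c$ and a diagram $\Gamma$, let $H^c_\Gamma\subseteq Y^{\ot4}$ be the space where $P^c_e=1$ for $e\in\Gamma$, and $P^c_e=0$ for each further edge $e$ such that $\Gamma\cup\{e\}$ is a diagram. By descending induction,
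\[
\bigcap_{e\in\Gamma_0}\im P^c_e=\sum_{\Gamma\supseteq\Gamma_0}H^c_\Gamma .
\]
By Lemma \ref{lem:angles}, the orthogonal projections $R^c_\Gamma$ onto these spaces satisfy $\|R^c_\Gamma R^c_{\Gamma'}\|\leq q^{-1/2}$ for $\Gamma\neq\Gamma'$. Clearly $K(\Gamma)\ot H^c_\Gamma\subseteq\mathcal K$. We show that these spaces, with $\Gamma$ mixed, span $\mathcal K$. By Proposition \ref{prop:general}(\ref{g:paths}), symmetrizing then gives \eqref{eq:G}. Suppose that a unit vector $G\in\mathcal K$ is orthogonal to all of them.

\claim{Claim 1:} $R^c_\Gamma G$ is negligible for every mixed $\Gamma$.

\claim{Proof of Claim 1:} Fix $p$, and let $\Lambda$ consist of the $P^c_e$ with $e\in\Gamma$ in the pairing $p$. Every other elementary projection of this pairing has a negligible product with $R^c_\Gamma$. For the line $c$ this follows from the definition of $H^c_\Gamma$. For another line it follows because $\Gamma$ has an edge outside $p$. So $R^c_\Gamma G$ is at negligible distance from $R^c_\Gamma\Pi_\Lambda G\in W_p(\Lambda)\ot H^c_\Gamma$. The three spaces $W_p(\Lambda)$ intersect in $K(\Gamma)$, and only finitely many subspaces of $E^{\ot4}$ can occur, independently of $m$. Hence $R^c_\Gamma G$ is at negligible distance from $K(\Gamma)\ot H^c_\Gamma$, to which it is orthogonal.

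\claim{Claim 2:} $\Pi_\Lambda G$ is negligible for every non-empty label $\Lambda$ of a pairing $p$.

\claim{Proof of Claim 2:} Consider a product of elementary projections involving two pairings. Either it has negligible norm, or it is the projection onto $\bigcap_{e\in\Gamma_0}\im P^c_e$ for one line $c$ and a mixed $\Gamma_0$. In both cases its value on $G$ is negligible, by Claim 1.

Let $p'\neq p$, and let $\Pi'$ be the projection with empty label for $p'$. Modulo $W_{p'}$ we have $G\equiv(1-\Pi')G$. The operator $\Pi_\Lambda(1-\Pi')$ is a signed sum of $\nu^{O(1)}$ products involving two pairings. So $\Pi_\Lambda G$ is negligible modulo $W_{p'}$, for both $p'\neq p$. The label $\Lambda$ involves at most four points, and all lines through a centre share their letter $\beta$. Hence $W_p(\Lambda)\subseteq(W+M(B))_p$, with $B$ as in Proposition \ref{prop:general}(\ref{g:quartic}). That statement proves the claim.

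\smallskip
By Claim 2, $G$ is negligible modulo $W_p$ for all three $p$. Since $\bigcap_pW_p=0$, the vector $G$ is negligible. This is a contradiction for large $m$.
\end{proof}

We now use the cancellations at the nodes.

\begin{proposition}\label{prop:four}
For $m\gg0$, we have $(I^2)^\perp_4=\gl\cdot F$.
\end{proposition}
\begin{proof}
Write $G$ as in \eqref{eq:G}. We call $\Theta^c(y_0,y)$ the \emph{entry} from $y_0$ to $y$. For $a\in\End(E)$ and any function $g$, the entries $g(y_0,y)\,a^{(4)}T_c$ define an element of $\gl\cdot F$. We subtract such elements until $G$ vanishes. Let $\wT^c(y_0,y)$ be the entry of that marking of the same line whose slot $4$ is slot $3$ of $c$, written in the slot order of $c$. Both $\Theta^c$ and $\wT^c$ take values in
\[
L'_c=(A_\alpha\ot E)\boxtimes\beta+\alpha\boxtimes(A_\beta\ot E).
\]

Let $P=(d,h)$ be a node, let $u=s+d$, and let $f=\sum_t\psi(ht)\xi[st,tu]\in I$ be as in Lemma \ref{lem:quadrics}(c). Then $f\circ G\in I_2^\perp\subseteq\wW$. When $f$ acts on opposite slots of \eqref{eq:G}, it either kills a letter or leaves a letter. When it acts on slot $4$ and a neighbour, it leaves an element of $\wW$. It remains to let it act on the slots $1,2$ or $2,3$, in this order since $s\neq u$. The sum over $t$ then selects the lines through $P$. We obtain
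\begin{equation}\label{eq:star}
\sum_{c\ni P}\eps_c\sum_{v,y}\psi(hv)\Big(\xi_{12}\Theta^c(vs,y)\,[uv,y]+\xi_{12}\wT^c(uv,y)\,[y,vs]\Big)\in\wW .
\end{equation}

\claim{Claim:} Fix data as in Lemma \ref{lem:lines}. Let $Z^c\in L'_c$ be given for all $c$ not parallel to $\tau$. Suppose that $\sum_{c\ni P}\eps_c\xi_{12}Z^c\in W$ for all good nodes $P$ and all $\xi\in(W+U_P)^\perp$. Then $Z^c=(a^{(3)}+a'^{(4)})T_c$, with $a,a'$ independent of $c$. If slot $3$ of every $Z^c$ lies in $A_{\alpha^T}$, we can take $a=0$. The same holds for slot $4$, $A_{\beta^T}$ and $a'$.

\claim{Proof of Claim:} Let $c,c'$ have the same marking and meet in a good crossing. Choose $\xi\in W^\perp$ equal to a product of covectors on $A_\alpha\ot A_\beta$, and zero on the other summands of $D_c$. Then $\xi_{12}(Z^c-Z^{c'})$ has rank at most two and lies in $W\cap M(B_\alpha+B_\beta)$. So it is zero, and hence $Z^c=Z^{c'}$. By Lemma \ref{lem:lines}(b), $Z^c=Z_{\alpha\beta}$ depends only on the marking.

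Now take a good centre for $(w,\beta)$ and a test $\xi,\xi'$. Only the markings $(\alpha,\beta)$ contribute to the sum, since $\xi$ vanishes on the slots $1,2$ of the others. Applying $\xi'$ gives the first condition in \eqref{eq:tests}. The second is obtained in the same way at a centre for $(w,\beta^T)$, whose lines have the types of the pairs $(\beta,\alpha)$. By Proposition \ref{prop:tests}, $Z_{\alpha\beta}=\sum a_i^{(i)}T_{\alpha\beta}$. If a slot always stays in its space $A_\gamma$, the corresponding $a_i$ is a scalar by Proposition \ref{prop:general}(\ref{g:scalar}). This proves the claim.

\smallskip
When we do not specify $\tau$ below, we take $\tau=(0,1)$, which is parallel to no line.

\claim{Step 1: entries changing both vertices.} Let $y=v's'$ with $v'\neq v$ and $s'\neq s$. Use nodes with $u\notin\{v',s'\}$. The components of $\wW$ at $(uv,y)$ then lie in $W$. If $v\neq s$, the entries $\Theta^c(vs,y)$ are the only ones contributing to this component of \eqref{eq:star}, and the Claim applies to them.

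If $v=s$, there is a second contribution. The component is $\psi(hs)X+\psi(hu)X'^T$, where
\[
X=\sum\eps_c\xi_{12}\Theta^c(ss,y),\qquad X'=\sum\eps_c\xi_{12}\wT^c(uu,y).
\]
At a crossing, with $\xi$ as in the proof of the Claim, $X\in A_{\alpha^T}\ot E$ and $X'^T\in A_{\beta^T}\ot E$ have rank at most two. So both vanish. Thus all entries changing both vertices depend only on the marking. Then twin centres give the same $X$ and $X'$, with opposite values of $\psi(hs)\psi(hu)=\psi(hd)$. Hence $X\in W$, and the proof of the Claim applies again.

After subtracting an element of $\gl\cdot F$, all entries changing both vertices vanish.

\claim{Step 2: entries changing one vertex.} Let $\sigma=s+s'\neq0$ and $\theta\in\F$. Put $\tau=(\sigma,\theta)$, and use good nodes with $d\neq\sigma$. By Step 1, only the entries $\Theta^c(vs,vs')$ contribute to the components of \eqref{eq:star} at the pairs $(uv,vs')$. Multiply these components by $\psi((h+\theta)v)$ and sum over $v$. Since $P+\tau$ lies on no line, the result lies in $W$. So the Claim applies to $Z^c=\sum_v\psi(\theta v)\Theta^c(vs,vs')$. In the same way, the pairs $(u'v,vs)$ treat the entries $\wT^c(uv,u'v)$.

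After a subtraction, these Fourier coefficients vanish unless $c$ is parallel to $\tau$, that is, unless $\theta=\lambda_c\sigma$. So for $\sigma=v+v'\neq0$ we can write
\[
\Theta^c(vs,v's)=\psi(\lambda_c\sigma s)\,\Xi^c_{vv'},\qquad \wT^c(uv',uv)=\psi(\lambda_c\sigma u)\,\widetilde\Xi^c_{vv'} .
\]
Put $Z^c=\Xi^c_{vv'}+\psi(\mu_c\sigma)\widetilde\Xi^c_{vv'}\in L'_c$. These entries together contribute
\[
\sum_{s,t,u}\chi_c(s,t,u,v)\,\psi(\lambda_c\sigma s)\,Z^c[st,tu,uv,v's]
\]
to $G$. For $s\notin\{v,v'+d\}$, the component of \eqref{eq:star} at $(uv,v's)$ gives
\[
\sum_{c\ni P}\eps_c\,\psi(\lambda_c\sigma s)\,\xi_{12}Z^c\in W .
\]
At a crossing the two characters of $s$ are distinct, and they stay independent when two values of $s$ are omitted. So $Z^c=0$, by the rank argument in the proof of the Claim. Every line has a crossing. Hence these entries cancel in $G$, and we may delete them.

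\claim{Step 3: diagonal entries.} Only the diagonal entries remain. Expand
\[
\Theta^c(vs,vs)=\sum_{\theta,k}\psi(\theta v+ks)\,\Theta^c_{\theta k},\qquad\wT^c(uv,uv)=\sum_{\theta,k}\psi(ku+\theta v)\,\wT^c_{k\theta}.
\]
Let $\theta\neq0$ and $\tau=(0,\theta)$. At a good node, take the Fourier coefficient of \eqref{eq:star} in $v$ as in Step 2, and then in $s$. This gives
\[
\sum_{c\ni P}\eps_c\,\xi_{12}\big(\Theta^c_{\theta k}+\psi(kd)\,\wT^c_{k\theta}\big)\in W .
\]
If $k\neq0$, both values of $\psi(kd)$ can be prescribed. So the Claim applies to the sum and to the difference. It follows that $\Theta^c_{\theta k}=a^{(4)}T_c$, and we subtract this. If $k=0$, the Claim gives $\Theta^c_{\theta0}+\wT^c_{0\theta}=(a^{(3)}+a'^{(4)})T_c$. These two coefficients enter $G$ only through their sum, so their contribution also lies in $\gl\cdot F$.

\claim{Step 4: constants.} Averaging over the four markings, we are left with
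\[
G=\sum_c\sum\chi_c(s,t,u,v)\,Z^c[st,tu,uv,vs],\qquad Z^c\in N_\alpha\boxtimes\beta+\alpha\boxtimes N_\beta,
\]
where the tensors $Z^c$ of one line are rotations of each other. At a node $P$ take $f$ as above and $f'=\sum_v\psi(hv)\xi'[uv,vs]$, with $\xi,\xi'\in(W+U_P)^\perp$. If $f,f'$ act on opposite slots, one of them kills a letter. So $ff'\circ G=0$ means that
\[
\xi_{12}\xi'_{34}\sum_{c\ni P}\eps_cZ^c=0 .
\]
At a crossing, the sum therefore lies in $W_{(12|34)}$. It is cyclically invariant, so it lies in $W_{(14|23)}$. By its form it lies in $W_{(13|24)}$. Hence it is zero. Each term of $Z^c$ has three slots in the spaces $A_\gamma$ prescribed by the marking, so the four markings can be separated. As before, $Z^c$ depends only on the marking.

At a centre take a test. Each term of $Z^c$ has the slots $1,2$ or the slots $3,4$ in the prescribed spaces. So again only one marking of each line contributes, and we obtain \eqref{eq:tests}. By Proposition \ref{prop:tests}, $Z^c=\sum a_i^{(i)}T_c$. Hence $G\in\gl\cdot F$.
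\end{proof}

\begin{proposition}\label{prop:five}
For $m\gg0$, we have $(I^2)^\perp_5=V\cdot F$ and $(I^2)^\perp_6=0$.
\end{proposition}
\begin{proof}
Let $G\in(I^2)^\perp_5$. For $f\in I_2$ we have $f\circ G=\varphi(f)\circ F$ for a unique $\varphi(f)\in V^*$. For $z\in V^*$, Proposition \ref{prop:four} gives $z\circ G\in\gl\cdot F$. Hence there is $a_z\in\End(V^*)$, acting on $R$ as a derivation, such that
\begin{equation}\label{eq:five}
z\,\varphi(f)-a_zf\in I_2\qquad\text{for all }f\in I_2 .
\end{equation}
Recall that the components of $I_2$ lie in $W^\perp$, which contains no non-zero matrix of rank at most two. Let $f=\xi[y,y']$, with $\xi\in W^\perp$ and $y,y'$ distant. Take $z$ supported on a further arrow $y''$. The components of \eqref{eq:five} away from $y,y'$ show that $\varphi(f)$ is supported on $y$ and $y'$. The component at $(y,y'')$ shows that the part $\varphi_y(f)\in E^*$ depends only on $\xi$ and $y'$.

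\claim{Claim 1:} After subtracting an element of $V\cdot F$, we have $\varphi(\xi[y,y'])=0$ for all distant $y,y'$.

\claim{Proof of Claim 1:} For each $y'$, choose distinct $s,t,u,v$ which are not vertices of $y'$, and put $T=T^{stuv}$. Let $S\in E\ot E^{\ot4}$ be the component of $G$ at $(y',st,tu,uv,vs)$, and let $S'$ be a contraction of $S$ in the factor of $y'$. The derivatives of $G$ along the $i$-th arrow of the cycle lie in $\gl\cdot F$. Their components at $y'$ and the other three arrows therefore lie in the product of $E$ with the contractions of $T$ in slot $i$. So $S'=a_i^{(i)}T$ for each $i$, with some $a_i\in\End(E)$.

From $a_1^{(1)}T=a_2^{(2)}T\in W_{13}$ and the invertibility of $(m_{\alpha\beta})$, we see that $a_1^{(1)}$ preserves $W$. By \eqref{eq:stab}, $a_1$ is a scalar. Thus $S=e\ot T$ with $e\in E$. Subtracting a multiple of $e[y']F$ for each $y'$ makes all these components $S$ zero. Then $\varphi_{st}(\xi[st,y'])$ contracts $T$ to zero, so it vanishes. This proves the claim.

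\claim{Claim 2:} Now $G=0$.

\claim{Proof of Claim 2:} By Claim 1 and \eqref{eq:five}, all components of $a_z\xi[y,y']$ lie in $W^\perp$. By \eqref{eq:stab}, all blocks of $a_z$ with respect to the arrows are scalars. So for every $f\in I_2$ the components of $a_zf$, and hence those of $z\varphi(f)$, lie in $W^\perp$. Therefore $\varphi=0$, that is, $I_2\circ G=0$.

Thus $G$ lies in $\wW$ on every pair of slots. Let $Q_j=1-\Pi_\emptyset$ for the pair $\{1,j\}$. Then $G\equiv Q_jG$ modulo $W_{1j}$. Since $W_{1i}\cap W_{1j}=0$, every operator $X$ on $Y^{\ot5}$ satisfies
\[
\|XG\|\leq C\max(\|XQ_iG\|,\|XQ_jG\|)\qquad(i\neq j).
\]
Applying this three times gives $\|G\|\leq C^3\|Q_iQ_jQ_kG\|$ for some distinct $i,j,k$. Among three edges at slot $1$, two have it as source or two have it as target. So $Q_iQ_jQ_k$ has negligible norm, and $G=0$.

\smallskip
Finally let $G\in(I^2)^\perp_6$, and suppose that $z\circ G=XF\neq0$, with $z$ supported on one arrow. Then $G$ has a non-zero component at this arrow, an arrow in the support of $X$, and a cycle on four further vertices. Differentiate along an arrow of the cycle. We get an element of $V\cdot F$ with a non-zero component at five arrows containing no closed walk of length four. This is impossible, so $G=0$.
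\end{proof}

Putting these results together, we obtain the main theorem.

\begin{theorem}\label{thm:main}
Let $K$ be a field of characteristic zero, and let $F$ be the quartic \eqref{eq:F} in $n=4^mb$ variables. For $m\gg0$, the algebra $A=K[x_1,\ldots,x_n]/\ann(F)$ is Artinian Gorenstein of embedding dimension $n$ and socle degree four, and $T^1(A)=0$. No standard graded Artinian Gorenstein algebra of socle degree one, two or three is rigid.
\end{theorem}
\begin{proof}
The form $F$ is defined over $\Q$. The conditions \eqref{eq:goal} hold by Lemma \ref{lem:quadrics}(d) and Propositions \ref{prop:four} and \ref{prop:five}. The last statement is Remark \ref{rem:small}.
\end{proof}

\section{Consequences and Remarks}\label{S:cons}

Let $A=R/I$ be as in Theorem \ref{thm:main}. We first answer the question on liftings raised in the introduction.

\begin{corollary}
Let $B$ be a complete Noetherian local $K$-algebra, and let $z_1,\ldots,z_d$ be a regular sequence with $B/(z_1,\ldots,z_d)\cong A$. Then $B\cong A[\![z_1,\ldots,z_d]\!]$. In particular, $A$ is not an Artinian reduction of any reduced complete Cohen--Macaulay local $K$-algebra.
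\end{corollary}
\begin{proof}
The ring $B$ is finite and flat over $K[\![z_1,\ldots,z_d]\!]$. The obstruction to lifting a trivialization from $B/(z)^i$ to $B/(z)^{i+1}$ lies in $T^1(A)\ot(z)^i/(z)^{i+1}=0$. Now pass to the limit.
\end{proof}

\begin{corollary}
If $f\in I$ and all partial derivatives of $f$ lie in $I$, then $f\in I^2$. Equivalently, the sequence
\[
0\to I/I^2\to\Omega_{R/K}\ot_RA\to\Omega_{A/K}\to0
\]
is exact, although $A$ is Artinian and not reduced.
\end{corollary}
\begin{proof}
The polynomials in question form the orthogonal of $I^\perp+V\cdot I^\perp$, which equals $(I^2)^\perp$.
\end{proof}

\begin{remark}
Let $K$ be algebraically closed. Since $T^1(A)=0$, the Hilbert scheme of points of $\mathbb A^n$ is smooth at $[I]$, and the subschemes isomorphic to $\operatorname{Spec}A$ form an open subset (see \cite{Har}). So the Gorenstein locus has a generically smooth elementary component whose general points all define the same non-reduced algebra.
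\end{remark}

\begin{remark}
A tensor product of rigid algebras is rigid. So there are rigid standard graded Artinian Gorenstein algebras in every socle degree divisible by four. We do not know the least embedding dimension of a non-reduced rigid Artinian Gorenstein algebra. Our construction does not decide whether a singular reduced curve can be rigid.
\end{remark}

\end{document}
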